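# Poisson statistics of the Lifshitz states of maximal entropy random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider maximal entropy random walk on a periodic lattice of side $L$ and dimension $d\ge2$, with links removed independently. We prove that the largest eigenvalues of the adjacency matrix converge to a Poisson process on an explicit scale of order $(\ln L)^{-1-2/d}$. Each of them belongs to a single spherical Lifshitz state. The entropy rate therefore has Gumbel fluctuations. Above the percolation threshold, the relaxation time grows as $(\ln L)^{1+2/d}$ with a Fréchet distributed amplitude. The sphere selected by the walk is not the largest ball free of defects. These results follow from a ratio limit theorem for the Lifshitz tail.

---

It has been understood since the work of Lifshitz [1] that the lowest states of a disordered medium live in rare regions without impurities. Burda, Duda, Luck and Waclaw [2] found that such regions also govern maximal entropy random walk (MERW). They argued heuristically and numerically that on a diluted lattice the walker settles in the largest nearly spherical region free of defects. Much of this picture is now rigorous in related settings. Lifshitz tails are well understood at logarithmic precision [3,4], and have been established for link dilution [5]. A walk conditioned to survive among site obstacles localizes in one ball, with the expected profile [6]. MERW itself has been analyzed in random environments on the line [7].

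Far less is known about the competition between different spheres. The strongest result we know of is due to Sznitman [8]. For Poissonian obstacles in the continuum, he proved that the spectral gap is at least of order $(\ln L)^{-1-2/d}$, and left open whether this is its true order. Poisson statistics at a spectral edge are known for potentials with doubly exponential tails, and for one-dimensional or modified Anderson models with regular disorder [9]. For Bernoulli disorder they were recently proved inside the spectrum in one dimension [10]. In higher dimensions Anderson localization is known near the edge [11], but we know of no limit law for the extreme eigenvalues.

In this Letter we obtain that law for the diluted lattice, in every dimension $d\ge2$ and at every dilution. First, we show that the leading eigenvalues form a Poisson process, which gives the exact order, constant and distribution of the gap. Second, we deduce the stationary state and the relaxation time of MERW. Third, we show that the largest perfect ball loses the competition. The proof compares probabilities by modifying the lattice. It is indebted to Kesten's pattern and ratio theorems for self-avoiding walks [12], to the environment switching of [6], and to the dilation of obstacles in [8], which has no direct lattice counterpart.

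Let each link of the torus $(\mathbb Z/L\mathbb Z)^d$ be *open* (kept) with probability $p\in(0,1)$ and *closed* (removed) with probability $q=1-p$, independently. The simulations of [2] remove non-adjacent links, but its estimates are those of this independent model. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of the adjacency matrix $A$, with normalized eigenvectors $\psi_k$. MERW runs on the cluster carrying $\lambda_1$, with transition probabilities $A_{yy'}\psi_1(y')/(\lambda_1\psi_1(y))$. Its stationary distribution is $\psi_1^2$ and its entropy rate is $\ln\lambda_1$.

Denote by $v_d$ the volume of the unit ball. Let $\varphi\ge 0$ be the normalized Dirichlet ground state of this ball, extended by zero, and $j^2$ its eigenvalue. Put $\nu=d|\ln p|$ and

$$R=\Big(\frac{\ln L}{v_d|\ln p|}\Big)^{1/d},\qquad t=\frac{d^2R^2\ln L}{2j^2}=\frac{\nu d\,v_dR^{d+2}}{2j^2},\qquad x_*=\frac{tj^2}{R^2}.\tag1$$

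Let $T_1<T_2<\dots$ be the points of a unit-rate Poisson process on $(0,\infty)$.

**Theorem.** *There are deterministic numbers $x_L\sim x_*$ and random nodes $z_k$ such that the following holds as $L\to\infty$.*

*(a) For each fixed $m$, in distribution,*

$$\big(t(2d-\lambda_k)-x_L\big)_{k\le m}\longrightarrow(\ln T_k)_{k\le m}.\tag2$$

*Jointly, the positions $z_k/L$ become uniform, independent of each other and of the $T_k$.*

*(b) For each $k$ and a suitable sign, $\|\psi_k-R^{-d/2}\varphi((\cdot-z_k)/R)\|_2\to0$ in probability.*

*(c) If $p>p_c$, the percolation threshold, then $\lambda_1$ and $\lambda_2$ belong to the giant cluster with probability tending to one. The relaxation time $\tau=(1-\lambda_2/\lambda_1)^{-1}$ of MERW obeys*

$$\mathbb P(\tau\le 2dt\,u)\to e^{-1/u},\qquad u>0.\tag3$$

*(d) Among Euclidean balls centered at nodes and containing no closed link, consider those of maximal radius. For each fixed $M$, with probability tending to one, none has its center within distance $MR$ of $z_1$.*

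In particular, $t(\lambda_1-\lambda_2)$ tends to an exponential variable of mean one. The entropy rate, centered and multiplied by $2dt$, tends to the standard Gumbel variable $-\ln T_1$.

We begin the proof with a single box. Set

$$S=R^{d-1},\qquad K=\lfloor(\ln R)^{2/3}\rfloor,\qquad \Lambda=\{1,\dots,\ell\}^d,$$

where $\ell\in[R^{d+2},2R^{d+2}]$ is a multiple of $K!$. Links leaving $\Lambda$ count as closed, and functions vanish outside $\Lambda$. The letters $c,C$ denote positive constants independent of $R$, and $\|\cdot\|$ is the $\ell^2$ norm.

Let $H=2d-A$ on $\Lambda$, and let $V=H\mathbf 1$ be the number of closed links at each node. The quadratic form of $H$ is

$$Q(g)=\sum_{\rm open}(g_y-g_{y'})^2+\sum_{\rm closed}(g_y^2+g_{y'}^2)=\|\nabla g\|^2+W(g),\qquad W(g)=2\sum_{\rm closed}g_yg_{y'},\tag4$$

where $\nabla$ runs over all links of $\mathbb Z^d$. We shall use the usual localization formula, which follows by expanding $Q$. If $\sum_\alpha\chi_\alpha^2=1$ and $\sum_\alpha(\nabla\chi_\alpha)^2\le\varepsilon$ on every link, then

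$$\sum_\alpha Q(\chi_\alpha g)\le Q(g)+d\varepsilon\|g\|^2.\tag5$$

Let $E$ be the lowest eigenvalue of $H$, and $f\ge0$ its eigenvector normalized by $\|f\|^2=t$. Define $X=tE=Q(f)$ and $F(x)=\mathbb P(X\le x)$. A *level* is any deterministic sequence $x\sim x_*$. Our main task is to prove that, for every level and every fixed real $s$,

$$F(x+s)/F(x)\to e^s.\tag6$$

This requires control of a probability of size $e^{-cR^d}$ up to a factor $1+o(1)$.

We first describe the configurations which contribute to $F$. The eigenvalue equation gives $f_y\le2d\,f_{y'}$ across any open link. Let $D$ be a cube of side $r$ containing a node with $V\ge1$. Following a path in $D$ up to the first such node, we get

$$\max_Df\le(2d)^{dr}\sum_DVf.\tag7$$

Tile $\Lambda$ by blocks of side $K$, and let $U$ be the union of the blocks containing no closed link. In any other block, each node is joined to a closed link by an open path of length at most $dK$. The Cauchy–Schwarz inequality along this path gives

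$$Q(g)\ge\kappa\sum_{y\notin U}g_y^2,\qquad\kappa^{-1}=K^d(dK+1).\tag8$$

Call a family of configurations *regular* if, uniformly over it,

$$X\le(1+o(1))x_*\qquad\text{and}\qquad |U|\le(1+o(1))v_dR^d.$$

Regularity survives $O(S)$ modifications of bounded size, provided each raises $X$ by $O(1)$. The next lemma is a version of the classical Lifshitz picture [3,4,6].

**Lemma 1.** *Uniformly over a regular family, $X\sim x_*$, and the second eigenvalue of $H$ exceeds $E+cR^{-2}$. There is a node $z$ such that, with $B$ the ball of center $z$ and radius $R$, and $\Phi=\sqrt t\,R^{-d/2}\varphi((\cdot-z)/R)$,*

$$R^{-2}\|f-\Phi\|^2+\|\nabla(f-\Phi)\|^2+W(f)+|U\triangle B|=o(R^d).\tag9$$

*Moreover,*

$$\|f\|_\infty\le CR,\qquad\|f\|_1\le CR^{d+1},\qquad\sum Vf\le CS,\qquad\sum_{y\notin U}f_y=o(R^d).\tag{10}$$

*Proof.* Take any sequence of unit vectors $g\ge0$ with $Q(g)\le(1+o(1))j^2/R^2$. Interpolate $g$ multilinearly and rescale lengths by $R$, preserving the norm asymptotically. By (8), the mass outside $U$ tends to zero. Subtracting a slowly vanishing constant and taking the positive part gives functions $u$ with

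$$\|u\|_2\to1,\qquad\|\nabla u\|_2^2\le j^2+o(1),\qquad|\{u>0\}|\le v_d+o(1).$$

We use two standard facts [13]. A bounded sequence in $H^1$ which tends weakly to zero under all translations tends to zero in $L^r$ for some $r>2$. The Faber–Krahn inequality $\|\nabla u\|_2^2\ge j^2(v_d/|\{u\ne0\}|)^{2/d}\|u\|_2^2$ is an equality only for ground states of balls.

By the first fact, a translated subsequence converges weakly and almost everywhere to some $u_0\neq0$. Let $m=\|u_0\|_2^2$ and $|\{u_0>0\}|=\alpha v_d$, so that $0<\alpha\le1$. For each $\varepsilon>0$, the set $\{|u-u_0|>\varepsilon\}$ has measure at most $(1-\alpha)v_d+o(1)$. Apply Faber–Krahn to $u_0$ and to $(|u-u_0|-\varepsilon)_+$, and let $\varepsilon\to0$. Both squared norms split asymptotically between $u_0$ and $u-u_0$, so

$$1\ge m\alpha^{-2/d}+(1-m)(1-\alpha)^{-2/d},$$

the last term being absent if $m=1$. This forces $m=\alpha=1$, and $u_0$ is a translate of $\varphi$.

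The inequalities $R^2Q(g)\ge R^2\|\nabla g\|^2\ge j^2-o(1)$ are thus asymptotic equalities, and the gradients converge strongly. Also $U$ covers almost all of the limiting ball, and has no volume to spare. Taking $g=f/\sqrt t$ proves (9) and $X\sim x_*$.

Suppose that the second eigenvalue were also $(1+o(1))j^2/R^2$. We would have two vectors $g$ as above with disjoint supports. They are the positive and negative parts of the second eigenvector or, if it has one sign, its modulus and $f$. Both would be positive on almost all of $U$, a contradiction.

The kernel of $e^{-uH}$ is nonnegative and increases when links are opened. Comparison with the perfect lattice gives $\|e^{-uH}\|_{2\to\infty}\le Cu^{-d/4}$, and $u=R^2$ yields $\|f\|_\infty\le CR$. Finally, $\sum Vf=E\|f\|_1$, so (7) gives $\sum_{y\notin U}f_y\le R^{-2+o(1)}\|f\|_1$. Together with $\sum_Uf\le CR^{d+1}$, this proves (10). ∎

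Since $K^d\gg\ln\ell$, a union bound over sets of blocks gives $\mathbb P(|U|\ge u)\le e^{-(1-o(1))\nu u}$. Opening a ball gives $F(\gamma x_*)\ge L^{-d\gamma^{-d/2}-o(1)}$ for fixed $\gamma>0$. For $\gamma<1$, Lemma 1 shows that $X\le\gamma x_*$ forces $|U|\ge(1+c)v_dR^d$. Hence

$$F(\gamma x_*)\le L^{-d-c}\quad(\gamma<1),\qquad F(\gamma x_*)\ge L^{-d+c}\quad(\gamma>1).\tag{11}$$

For each level $x$, the same bounds provide $\eta\to0$ such that

$$\mathbb P\big(X\le x,\ |U|>(1+\eta)v_dR^d\big)\le e^{-R^{d-1/2}}F(x).\tag{12}$$

We may therefore always start from regular configurations. A property is called *typical* if, for every level $x$, it fails on a subset of $\{X\le x\}$ of probability $o(F(x))$.

Let us now establish (6) on the coarser scale $S$, by inserting or deleting a lattice plane.

**Lemma 2.** *For every level $x$, uniformly for $|s|\le CS$,*

$$\ln F(x+s)-\ln F(x)=s+o(S).$$

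*Proof.* Fix $a\in(0,1)$ and put $\sigma=\nu v_{d-1}(1-a^2)^{(d-1)/2}$, which can take any small positive value. We show that for $\varsigma=\pm1$, any $\varepsilon>0$ and large $R$,

$$F(x-\varsigma\sigma S+\varepsilon S)\ge e^{-\varsigma\sigma S-\varepsilon S}F(x).\tag{13}$$

Since $x$ and $a$ are arbitrary and $F$ is monotone, this gives the lemma for small $|s|/S$. Iteration gives the rest.

Consider the slice of $B$ at distance $aR$ from $z$ along the first axis, and define

$$\alpha S=\int_{\rm slice}(\partial_1\Phi)^2,\qquad\beta S=\int_{\rm slice}\big(|\nabla_\perp\Phi|^2-j^2R^{-2}\Phi^2\big).$$

The field $2\partial_1\Phi\,\nabla\Phi-(|\nabla\Phi|^2-j^2R^{-2}\Phi^2)e_1$ is divergence free in $B$. Rellich's identity gives $|\nabla\varphi|^2=2j^2/(dv_d)$ on the unit sphere, so (1) gives $|\nabla\Phi|^2=\nu$ on $\partial B$. The divergence theorem on the cap cut off by the slice then yields

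$$\alpha-\beta=\sigma.\tag{14}$$

Take a regular configuration with $X\le x$, and let $\mathcal N$ be the set of nodes within distance $5$ of a closed link. The following quantities are $o(R^d)$:

$$\#\{\text{closed links in }B\},\qquad|\{f>1\}\triangle B|,\qquad\sum_{f\le1}f^2,\qquad\sum_{\mathcal N}f^2.\tag{15}$$

The first three bounds follow from (9) and (10), since closed links within $U$ can only join different blocks. For the last, bound $f^2$ on $\mathcal N$ by nearby terms of (4), as in (8). Then use (9), the boundedness of $\nabla\Phi$, and the first bound.

Write $f_i$ for the restriction of $f$ to the $i$-th plane orthogonal to $e_1$. Assign to this plane the links going from its nodes in the positive directions. Fix a large integer $w$. By averaging, there is a plane $k$ within $o(R)$ of the slice such that the planes $k-10,\dots,k+w+10$ contribute only $o(S)$ to the errors (9) and (15). For these planes,

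$$\|f_{i+1}-f_i\|^2=(\alpha+o(1))S,\qquad\|\nabla_\perp f_i\|^2-E\|f_i\|^2=(\beta+o(1))S.$$

The second relation also holds for convex combinations of these $f_i$, since all of them approximate the same section of $\Phi$.

Construct $\tilde f$ by replacing $f_k,\dots,f_{k+w}$ with $w+\varsigma+1$ equally spaced values of their piecewise linear interpolation, shifting the later planes by $\varsigma$. By Jensen's inequality, the sum of squared longitudinal increments in this strip is at most $w/(w+\varsigma)$ times its old value. The number of planes changes by $\varsigma$. Thus $\|\nabla f\|^2-E\|f\|^2$ changes by at most

$$\Big[\Big(\frac{w^2}{w+\varsigma}-w\Big)\alpha+\varsigma\beta+o(1)\Big]S=\big[-\varsigma\sigma+O(1/w)+o(1)\big]S.$$

We modify the lattice accordingly. For $\varsigma=-1$, delete the plane $k+1$ with its links. For $\varsigma=1$, insert after plane $k$ an independent random plane, and require its links to be open within distance $5$ of $\{f>1\}$. The last two bounds in (15) show that $W$ increases by at most $o(S)$. Since $\|\tilde f\|^2\sim t$, the new configuration has $X\le x-\varsigma\sigma S+\varepsilon S/2$ when $w$ is large.

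It remains to compare probabilities. The requirement on the inserted plane concerns $(\sigma/|\ln p|+o(1))S$ links, so it has probability $e^{-\sigma S+o(S)}$. The deleted plane is independent of the others, and all but $o(S)$ of its links in $B$ are open. This event also has probability $e^{-\sigma S+o(S)}$. The choices of $z$ and $k$ cost only a power of $R$.

This proves (13) with the left side computed in a box of length $\ell+\varsigma$. The shorter box is contained in $\Lambda$. For the longer one, (5) applied to two translates of $\Lambda$ bounds its distribution function by $2F(\cdot+1)$. ∎

To descend from the scale $S$ to the scale $1$, we need to know how the ground state responds to a local change. Primes and bars refer to other configurations.

**Lemma 3.** *Let $\omega,\omega'$ be regular, and put $\xi=(H'-H)f$ and $a=\langle f,f'\rangle/t$. Let $\bar\omega$ contain all open links of $\omega'$ and satisfy $|\bar U|\le CR^d$. Then*

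$$0\le1-a\le C\|\xi\|_1/S,\qquad|f-f'|\le C\,\Gamma[\xi],\qquad\sum\bar V\,\Gamma[\xi]\le C\|\xi\|_1,$$

*where*

$$\Gamma[\xi]=\bar H^{-1}|\xi|+R^{2-d}\|\xi\|_1\,e^{-R^2\bar H}\mathbf 1 .$$

*In particular,*

$$\sum V'|f-f'|\le C\|\xi\|_1.\tag{16}$$

*Proof.* Put $T=R^2$. Let $\Pi$ project orthogonally to $f'$, and let $g=\Pi f=f-af'$. Then $(H'-E)g=\Pi\xi$, and $H'-E\ge c/T$ on the range of $\Pi$ by Lemma 1. Consequently

$$t(1-a^2)=\|g\|^2\le CT\langle g,\xi\rangle\le CR^3\|\xi\|_1,$$

which is the first bound.

Next write $g=\int_0^\infty e^{-u(H'-E)}\Pi\xi\,du$. By (10), the range $u\le2T$ contributes at most $CH'^{-1}|\xi|+C\|\xi\|_1f'/S$. For $u>2T$, factor out $e^{-T(H'-E)}$. The heat kernel bound and the gap give

$$\|e^{-(u-T)(H'-E)}\Pi\|_{1\to\infty}\le CR^{-d}e^{-cu/T},$$

so this range contributes at most $CR^{2-d}\|\xi\|_1e^{-TH'}\mathbf 1$. Also $f'\le CR\,e^{-TH'}\mathbf 1$. Adding $(1-a)f'$ and using monotonicity of the kernels gives the second bound.

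Since $\bar H\mathbf 1=\bar V$, we have $\sum\bar V\bar H^{-1}|\xi|=\|\xi\|_1$. The function $m(u)=\langle\mathbf 1,e^{-u\bar H}\mathbf 1\rangle$ is convex, so

$$\sum\bar Ve^{-T\bar H}\mathbf 1=-m'(T)\le2m(T/2)/T.$$

Here $m(T/2)$ is the survival probability of the walk generated by $-\bar H$, summed over starting points. Paths spending half their time or more in $\bar U$ contribute at most $2|\bar U|$, by Markov's inequality and symmetry of the kernel. By (8) and the Feynman–Kac formula, the other paths contribute at most $\ell^de^{-\kappa T/4}=o(1)$. Thus $m(T/2)\le CR^d$, which gives the third bound. ∎

We next show that the ground state is in contact with many defects.

**Lemma 4.** *There is $\theta>0$ with the following property. Outside a subset of $\{X\le x\}$ of probability at most $e^{-S}F(x)$, at least $cS$ nodes have $V\ge1$ and $f\ge\theta$.*

*Proof.* By (9), a regular configuration has a disk of radius $R/2$, orthogonal to $e_1$, on which $f\ge1$ at nine tenths of the $N\asymp S$ nodes. From each node follow the ray in direction $e_1$, stopping just before the first closed link.

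Take $\theta=(2d)^{-r}$ with $r$ a large integer. If fewer than $N/4$ rays end with $f\ge\theta$, then at least $n=\lceil N/2\rceil$ rays start with $f\ge1$ and end with $f<\theta$. On each of these, $f<1$ along the last $r$ links. Close one of those links on each of $n$ such rays. This can be done in $r^n$ ways.

The energy of $g=(f-1)_+$ is unaffected. Since $H\min(f,1)\ge0$ on the support of $g$,

$$Q(g)-E\|g\|^2\le E\langle g,\min(f,1)\rangle\le E\|f\|_1\le CS.$$

Also $\|g\|^2\sim t$. So $X$ rises by at most $CS$, with $C$ independent of $r$.

Given the disk and the set of modified rays, we recover the original configuration by reopening the first closed link on each ray. The regular exceptional configurations therefore have probability at most $R^C2^N(p/qr)^nF(x+CS)$. Apply Lemma 2, take $r$ large, and add (12). ∎

We shall also need links whose effect on $X$ is small, but does not vanish with $R$. Tile $\Lambda$ by *cells* of fixed side $r\ge4$. Fix a path in the cell which starts on its surface and then visits each of the $(r-2)^d$ interior nodes once. Call a cell a *maze* if:

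- all links between its surface nodes are open;
- all links of the path are open, except possibly the last;
- all its other links are closed.

The last link $\{y_i,y_i'\}$ of maze $i$ is its *switch*, $y_i'$ being the dead end. Flipping a switch changes neither $U$ nor the set of mazes, because all other links at $y_i'$ are closed. Let $\Delta_i\ge0$ be the value of $X$ with this switch closed, minus its value with the switch open.

Consider a regular configuration in which $\Delta_i$ or $f(y_i)$ is bounded. The flipped configuration is then regular, since with $f$ as trial function a flip raises $X$ by at most $2f(y_i)^2$. Let $f^o,f^c$ be the ground states with the switch open and closed, and let $a$ be their overlap. We have $f^c(y_i')=0$ and $f^o(y_i')=f^o(y_i)/(2d-E^o)$. Computing $\langle f^o,(H^c-H^o)f^c\rangle$ gives

$$a\,(2d-E^o)\,\Delta_i=f^o(y_i)f^c(y_i).\tag{17}$$

Since $V(y_i)\ge1$, applying (16) in both directions shows that $f^o(y_i)\asymp f^c(y_i)$. By (17) both are bounded, so Lemma 3 gives $a=1-O(1/S)$. Hence

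$$\Delta_i\asymp f(y_i)^2,\tag{18}$$

with constants independent of $r$. In particular, by (10), only $O(S)$ mazes have $\Delta_i$ in a given compact subset of $(0,1]$.

For a Lipschitz function $h\ge0$ with compact support in $(0,1]$, let $N^o(h)$ and $N^c(h)$ be the sums of $h(\Delta_i)$ over mazes with open and closed switches. We claim that in a regular configuration

$$\text{flipping a switch with }\Delta_0\le1\text{ changes }N^o(h)\text{ and }N^c(h)\text{ by }O(1).\tag{19}$$

Indeed, take another maze $i$ with $h(\Delta_i)\ne0$ before or after the flip. The four configurations obtained by setting switches $0$ and $i$ are regular. Their ground states are bounded at $y_0$ and $y_i$, by (18) and (16). Their values of $X$ therefore differ by $O(1)$.

Apply Lemma 3 with $\bar\omega$ obtained by opening *all* switches, and put $\Gamma_0=\Gamma[\mathbf 1_{\{y_0,y_0'\}}]$. This function does not depend on $i$. Flipping switch $0$ changes each factor on the right of (17) by at most $C\Gamma_0(y_i)$. So it changes $\Delta_i$ by at most $C\Gamma_0(y_i)+C/S$. There are $O(S)$ such mazes, and $\sum_i\Gamma_0(y_i)\le\sum\bar V\Gamma_0\le C$. This proves (19).

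**Lemma 5.** *For each $\delta\in(0,1)$ there are $r$ and $\delta_1>0$ such that, typically, at least $cS$ mazes have an open switch and $\Delta_i\in[\delta_1,\delta]$.*

*Proof.* Call a cell *usable* if it contains a node as in Lemma 4 and its sum of $Vf$ is at most $C_1r^d$. For $C_1$ large, (10) shows that a regular configuration satisfying the conclusion of Lemma 4 has at least $c_rS$ usable cells. By (7), $f\le e^{O(r)}$ on each of them.

Turn one usable cell into a maze $i$ with open switch. Then $X$ rises by at most $C_r$, and $\|\xi\|_1\le e^{O(r)}$. By (16), the new ground state $f'$ is at most $e^{O(r)}$ at the first interior node of the path. It decreases by a factor of at least $2$ at each further step, by backward induction from the dead end, since $2d-E'\ge3$. Thus

$$f'(y_i)\le b_r:=2^{-(r-2)^d}e^{O(r)},$$

and $b_r\to0$ as $r\to\infty$ because $d\ge2$.

Now apply (16) with the two configurations exchanged, at the node supplied by Lemma 4. This gives $\theta\le C_r\max_{\rm cell}f'$. The maze is connected, so $f'(y_i)\ge a_r$ for some $a_r>0$.

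Let $h_1$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[a_r,b_r]$ and supported in $[a_r/2,2b_r]$. Let $N$ be the sum of $h_1(f(y_i))$ over mazes with open switch. By (16), one insertion changes $N$ by at most $C_r$.

Let $\mathcal A_0$ be the set of regular configurations with $X\le x$ and $N\le\varepsilon S$. For $n<k=\lfloor\varepsilon S\rfloor$, let $\mathcal A_{n+1}$ consist of the results of one insertion in $\mathcal A_n$. On all these sets, $X\le x+C_rk$ and $N\le C_r\varepsilon S$. Each result of an insertion has at most $2^{dr^d}N$ predecessors, and an insertion changes the probability by a bounded factor. Hence

$$\mathbb P(\mathcal A_{n+1})\ge\frac{c_r}{\varepsilon}\big[\mathbb P(\mathcal A_n)-e^{-S/2}F(x)\big].$$

The subtracted term bounds the exceptional set of Lemma 4 at level $x+C_rk$, by Lemma 2, when $\varepsilon$ is small.

If $\mathbb P(\mathcal A_0)\ge2e^{-S/2}F(x)$, induction gives $\mathbb P(\mathcal A_0)\le(2\varepsilon/c_r)^kF(x+C_rk)$. For small $\varepsilon$, Lemma 2 makes this $o(F(x))$. So typically $N>\varepsilon S$. Taking $r$ large and using (18) finishes the proof. ∎

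The next lemma says that the switches are in equilibrium at unit temperature.

**Lemma 6.** *For each $h$ as above and each $\varepsilon>0$, typically*

$$|qN^o(h)-pN^c(e^\Delta h)|\le\varepsilon S.$$

*Proof.* Suppose first that $h$ is supported in $[b-\gamma,b+\gamma]$. Let $\mathcal A_0$ be the set of regular configurations with $X\le x$ and

$$qN^o(h)\ge e^{b+2\gamma}pN^c(h)+\varepsilon S.$$

Obtain $\mathcal A_{n+1}$ from $\mathcal A_n$ by closing any one switch with $h(\Delta_i)>0$. Do this $k=\lfloor\varepsilon'S\rfloor$ times. If $\varepsilon'$ is small, (19) shows that at every step $\omega\to\omega'$ we have $N^o(h;\omega)>0$ and $qN^o(h;\omega)\ge e^{b+2\gamma}pN^c(h;\omega')$.

Distribute the probability of $\omega$ among its successors with weights $h(\Delta_i)/N^o(h;\omega)$. We have $\mathbb P(\omega)=(p/q)\mathbb P(\omega')$, and $\Delta_i$ is unchanged by its own flip. So each $\omega'$ receives at most $e^{-b-2\gamma}\mathbb P(\omega')$. By Lemma 2,

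$$\mathbb P(\mathcal A_0)\le e^{-k(b+2\gamma)}F(x+k(b+\gamma))\le e^{-\gamma k+o(S)}F(x).$$

If instead $e^{b-2\gamma}pN^c(h)\ge qN^o(h)+\varepsilon S$, we open switches. The same count bounds the probability by $e^{k(b-2\gamma)}F(x-k(b-\gamma))$, which is again at most $e^{-\gamma k+o(S)}F(x)$.

For general $h$, use a Lipschitz partition of unity with small $\gamma$. The counts are $O(S)$, so replacing $e^{b\pm2\gamma}$ by $e^{\Delta_i}$ costs $O(\gamma S)$ in total. ∎

We can now prove (6). Expectations below are restricted to $|U|\le(1+\eta)v_dR^d$. This event is invariant under flips, and the restriction is harmless by (12).

Given $\delta$, Lemmas 5 and 6 provide $h$, supported in some $[\delta_1,\delta]$, for which $N^o(h)$ and $N^c(h)$ are typically at least $cS$. Opening a switch counted by $h$ lowers $X$ by at least $\delta_1$. Therefore

$$cS\,F(x+\delta_1)\le\mathbb E[N^c(h);X\le x+\delta_1]\le\frac qp\,\mathbb E[N^o(h);X\le x]\le CS\,F(x).$$

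Iterating with one fixed $\delta$, we obtain $F(x+s)\le C_sF(x)$ for every fixed $s$.

Put $Y=X-x$ and $Z=\max(N^o(\Delta h),c'S)$, with $c'>0$ so small that typically $Z=N^o(\Delta h)$. Let $G$ be smooth, constant near $-\infty$ and zero near $+\infty$. Write $\omega^i$ for $\omega$ with switch $i$ flipped. Pairing $\omega$ with $\omega^i$ gives the exact identity

$$\mathbb E\sum_{i\ \rm open}\frac{h(\Delta_i)e^{\Delta_i}G(Y+\Delta_i)}{Z(\omega)}=\frac pq\,\mathbb E\sum_{i\ \rm closed}\frac{h(\Delta_i)e^{\Delta_i}G(Y)}{Z(\omega^i)}.$$

By (19), $Z(\omega^i)=Z(\omega)+O(1)$. By Lemma 6, the right side is thus $\mathbb E[G(Y)N^o(h)/Z]+o(F(x))$. Subtract this from the left side and use

$$e^\Delta G(Y+\Delta)-G(Y)=\Delta\,(G+G')(Y)+O(\Delta^2).$$

The remainder vanishes for $Y$ above the support of $G$. The ratio $N^o(\Delta h)/Z$ is at most one, and typically equals one. We obtain

$$|\mathbb E\,(G+G')(Y)|\le(C_G\delta+o(1))F(x),$$

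where $C_G$ does not depend on $\delta$.

The laws of $Y$, divided by $F(x)$, are locally bounded measures on $[-\infty,\infty)$. Since $\delta$ is arbitrary, any subsequential limit $\mu$ annihilates $G+G'$. Now let $\rho$ be smooth, constant near $-\infty$ and zero near $+\infty$, with $\int\rho(u)e^udu=0$. Then $\rho=G+G'$ for the allowed choice $G(s)=e^{-s}\int_{-\infty}^s\rho(u)e^udu$.

Hence $\mu$ is a multiple of $e^sds$. In particular it has no atoms, even at $-\infty$. The normalization $\mu([-\infty,0])=1$ fixes the multiple and proves (6).

Let us return to the torus. Place in it $n=\lfloor L/(\ell+1)\rfloor^d$ mutually non-adjacent translates of $\Lambda$ on a regular grid, and define

$$x_L=\inf\{x:nF(x)\ge1\}.$$

By (11), $x_L$ is a level. Since $F(x_L-\varepsilon)<1/n\le F(x_L)$ for all $\varepsilon>0$, (6) gives

$$nF(x_L+s)\to e^s.\tag{20}$$

The boxes are independent and identically distributed. Their values of $X-x_L$ therefore converge to a Poisson process of intensity $e^sds$, with independent uniform positions. Its points are the $\ln T_k$.

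Call a box *low* if $X\le x_L+s$, with $s$ fixed. By (20), with probability tending to one, all low boxes are regular and have any given typical property. By Lemma 1, each has just one eigenvalue below $(x_L+s)/t$.

To control the space between the boxes, put $\ell'=R^{d+1}$. Choose a partition as in (5), with $\varepsilon=C/\ell'^2=o(1/t)$. Take one function supported in each box, and the others in small cubes of side $10\ell'$ covering the neighborhood of the gaps. This needs $O(L^d/(R\ell'^d))$ small cubes.

A box contains at least $c(\ell/\ell')^d$ disjoint small cubes, and it is low if one of them is. By independence, a small cube is low with probability at most $C(\ell'/\ell)^dF(x_L+s)$. The expected number of low cubes in the cover is thus $O(1/R)$.

By the min–max principle, $2d-\lambda_k$ is at most the $k$-th eigenvalue of the direct sum of the boxes. By (5), it is at least the $k$-th eigenvalue of the direct sum of boxes and small cubes, minus $o(1/t)$. Since $s$ is arbitrary, this proves (a), with $z_k$ the center given by Lemma 1 in the $k$-th lowest box.

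The normalized ground states of these boxes are orthonormal. Their Rayleigh quotients are within $o(1/t)$ of the corresponding torus eigenvalues, whose spacings are of order $1/t$ by (a). Expanding them in the $\psi_k$ and using induction on $k$ shows that they approach $\pm\psi_k$ in norm. With (9), this proves (b).

We can now decide whether the winning sphere is the largest perfect one. Call a ball of radius between $R/2$ and $2R$ *rough* if at least $c_0S$ of its nodes touch a closed link. Given that a ball is free of defects, its outgoing links are still independent. For small $c_0$, it is therefore rough except with probability $e^{-cS}$.

Let $n(\rho)$ be the number of links in a ball of radius $\rho$, where $\rho^2$ is an integer. Let $\rho_0\sim R$ be the largest radius with $L^dp^{n(\rho_0)}\ge R^{d+1}$. Considering disjoint balls shows that one of radius $\rho_0$ is free of defects with probability tending to one. A first moment bound excludes radius $2R$.

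By the divisor bound for sums of two squares, a sphere of radius $O(R)$ carries $O(R^{d-3/2})$ lattice points. The jumps of $n(\rho)$ are thus $o(S)$, and $L^dp^{n(\rho_0)}=e^{o(S)}$. A union bound over centers and radii in $[\rho_0,2R]$ shows that all the largest defect-free balls are rough, with probability tending to one.

A typical low box, however, contains no rough defect-free ball. Suppose a regular box contains one. By (10), $f\le C$ at half of the nodes of the ball which touch a closed link. So the ball has at least $cS$ links with $f\le C$ at both ends. Closing any $k=\lfloor\varepsilon S\rfloor$ of them raises $X$ by at most $Ck$, and can be done in at least $(c/\varepsilon)^k$ ways. The original configuration is recovered by specifying the ball and reopening all its links. Such configurations therefore have probability at most $R^C(C\varepsilon)^kF(x+Ck)$. For small $\varepsilon$, this is $o(F(x))$ by Lemma 2.

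Finally, by translation invariance, the expected mass of $\psi_1^2$ within distance $(M+5)R$ of the box boundaries tends to zero. By (b), with probability tending to one, any ball of radius at most $2R$ centered within $MR$ of $z_1$ lies inside the lowest box. This proves (d).

The dynamical statement needs two facts about percolation with $p>p_c$ [14]. The infinite cluster occupies less than half its mean share of a cube of side $m$ with probability at most $e^{-cm^{d-1}}$. Also, with probability tending to one, the giant cluster is the only cluster of the torus with diameter at least $L/4$.

Consider the event that every cube of side $\lfloor R/d\rfloor$ in a given box contains at least $cR^d$ nodes connected to distance $L/4$. By the first fact, its probability tends to one. This event and the event that the box is low are both increasing. By the Harris inequality, the former therefore holds in all low boxes with probability tending to one.

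The ground state of a low box is supported on one cluster, and it is positive on all but $o(R^d)$ nodes of $B$. That cluster is thus part of the giant one. The eigenvalues $\lambda_1,\lambda_2$ are simple by (a), so their eigenvectors are each supported on one cluster, which must be the giant one too.

On this cluster the transition matrix is similar to $A/\lambda_1$. Hence $\tau$ is its inverse spectral gap, that is, the relaxation time of the walk with exponential waiting times. Since $\lambda_1\to2d$ and $\ln(T_2/T_1)$ is exponential of mean one, (3) follows and the theorem is proved. On the square lattice, (3) reads

$$\frac{\pi j^2|\ln p|}{8(\ln L)^2}\,\tau\longrightarrow\frac1{\mathcal E},\qquad j\approx2.405,$$

where $\mathcal E$ is an exponential variable of mean one.

Some limits of these results should be noted. The centering $x_L$ is a quantile of the one-box distribution, and we have computed only its leading order. The gap, the relaxation time and the fluctuation scale do not depend on it. The time $\tau$ describes the final exponential approach to equilibrium, and does not include the journey from a distant starting point. The argument needs a surface $S\to\infty$, so it does not apply to the ladder of [2]. It answers the question raised in [8] for link dilution, and we make no claim about the continuum model.

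In conclusion, the Lifshitz spheres of a diluted lattice compete according to a Poisson law with an explicit scale, even though the disorder takes only two values. The heuristic argument of [2] correctly predicts the radius and profile of the localized state. The choice of sphere is settled at the much finer precision of single surface links, and the same scale sets the fluctuations of the entropy rate and the relaxation time of MERW.

---

[1] I. M. Lifshitz, Adv. Phys. **13**, 483 (1964).

[2] Z. Burda, J. Duda, J. M. Luck and B. Waclaw, Phys. Rev. Lett. **102**, 160602 (2009); arXiv:0810.4113.

[3] M. D. Donsker and S. R. S. Varadhan, Commun. Pure Appl. Math. **28**, 525 (1975); **32**, 721 (1979).

[4] A.-S. Sznitman, *Brownian Motion, Obstacles and Random Media* (Springer, 1998).

[5] W. Kirsch and P. Müller, arXiv:math-ph/0407047.

[6] J. Ding and C. Xu, arXiv:1807.08168; J. Ding, R. Fukushima, R. Sun and C. Xu, arXiv:1910.04449.

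[7] T. Duboux, L. Gerin and Y. Offret, arXiv:2503.15957.

[8] A.-S. Sznitman, *On the spectral gap in the Kac–Luttinger model and Bose–Einstein condensation*, arXiv:2203.08123.

[9] M. Biskup and W. König, arXiv:1311.0395; F. Germinet and F. Klopp, arXiv:1111.1505.

[10] Y. Han, arXiv:2610.21268.

[11] J. Ding and C. K. Smart, arXiv:1809.09041; L. Li, S. Liu and L. Zhang, arXiv:2609.30209.

[12] H. Kesten, J. Math. Phys. **4**, 960 (1963).

[13] P.-L. Lions, Ann. Inst. H. Poincaré Anal. Non Linéaire **1**, 109 and 223 (1984); J. E. Brothers and W. P. Ziemer, J. Reine Angew. Math. **384**, 153 (1988).

[14] R. Durrett and R. H. Schonmann, Probab. Theory Relat. Fields **77**, 583 (1988); A. Pisztora, ibid. **104**, 427 (1996); M. D. Penrose and A. Pisztora, Adv. Appl. Probab. **28**, 29 (1996).
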